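\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tp}{top}

\title[Complexity bounds at every length]{Effective complexity bounds at every length, for
integer bases and for the steering word of $(3/2)^n$}
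\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p(n)$ count the blocks of length $n$ in the base-$b$ expansion of a real algebraic
irrational number. Stephan, improving on Bugeaud and Evertse, showed that
$p(n)>n(\log n)^\eta$ for infinitely many $n$ when $\eta<1/2$. We prove a bound of this shape at
every length: if $\eta<1/19$, then $p(n)>n(\log n)^\eta$ for all $n\ge n_0$, and $n_0$ is
effectively computable. We also show that every interval $[n,n(\log n)^{10}]$ with $n$ large
contains an $m$ with $p(m)\gg m\log m/(\log\log m)^2$, which raises $1/2$ to $1$. Both results
hold for the steering word of $(3/2)^n$ too. The proofs are elementary. In place of the Subspace
Theorem they use a derivation on the rational numbers formed from blocks of digits.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Complexity bounds}
For an integer $b\ge2$ and a real algebraic irrational number $\xi$, let $p(n,\xi,b)$ be the
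number of distinct blocks of $n$ digits in the base-$b$ expansion of $\xi$. One expects
$p(n,\xi,b)=b^n$. By a theorem of Adamczewski and Bugeaud \cite{AB07}, $p(n,\xi,b)/n$ tends to
infinity. Their proof is ineffective and gives no rate. Rates have been obtained along a
subsequence:
\begin{equation}\label{eq:limsup}
  \limsup_{n\to\infty}\frac{p(n,\xi,b)}{n(\log n)^\eta}=\infty
\end{equation}
holds for $\eta<1/11$ by Bugeaud and Evertse \cite{BE08}, and for $\eta<1/4$ and then
$\eta<1/2$ by Stephan \cite{Ste26b}, \cite[Thm.~A]{Ste26c}. Stephan's results also cover the
steering word of $(3/2)^n$ \cite[Thm.~C]{Ste26c}.

A statement like \eqref{eq:limsup} says nothing about a prescribed length. Our main result is
part~(i) of the next two theorems, where the upper limit becomes a limit.

\begin{theoremA}
Let $b\ge2$ be an integer, $\xi$ a real algebraic irrational number, and $\eta<1/19$. There are
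effectively computable $n_0$ and $c_0>0$ such that for every $n\ge n_0$:
\begin{enumerate}
\item[(i)] $p(n,\xi,b)>n(\log n)^\eta$;
\item[(ii)] $p(m,\xi,b)>c_0\,m\log m/(\log\log m)^2$ for some $m$ with
  $n\le m\le n(\log n)^{10}$.
\end{enumerate}
\end{theoremA}

\begin{theoremB}
Let $m_k$ be the integer nearest to $(3/2)^k$. The conclusions of Theorem~A hold for the subword
complexity of the steering word $(2m_{k+1}-3m_k)_{k\ge0}$.
\end{theoremB}

The exponent in (i) depends neither on $b$ nor on the degree of $\xi$. Part (ii) gives
\eqref{eq:limsup} for both words and every $\eta<1$, and it says where the good lengths lie.
Both theorems are cases of Theorem~\ref{thm:main}.

\subsection*{The method}
Suppose $p(n)\le Cn$ for one large $n$. There are three steps.
\begin{itemize}
\item The Rauzy graph gives $w_0\xi=\sum_{k\in\cK}w_{i(k)}x^k$ with $x=1/b$. Here $\cK$ is sparse
  and there are only $O(C)$ rational numbers $w_i$ (Section~\ref{sec:sparse}).
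\item Inserting this into the equation of $\xi$ gives a long relation between the $w_i$ and the
  powers of $x$. We cut it into short relations. A derivation that respects the short relations
  therefore treats $\xi$ as a constant (Section~\ref{sec:der}).
\item Differentiating gives a linear relation whose coefficients grow with $k$. It first confines
  $\cK$ to a generalised arithmetic progression of small rank, so that the second step can be
  used over a much longer range. In that range local patterns repeat, and this yields a rational
  approximation that contradicts Liouville's inequality (Section~\ref{sec:all}).
\end{itemize}
If the complexity is also small at somewhat larger lengths, the last step is much cheaper. This
gives part (ii) (Section~\ref{sec:window}).

\subsection*{What is not proved}
The natural common strengthening of (i) and (ii) is $p(n)>n(\log n)^\eta$ for all large $n$ and
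every $\eta<1$. We do not reach it. We also leave the continued fraction theorem and the
interval theorem of \cite{Ste26c} as they are.

\subsection*{Prior work}
The results of \cite{AB07,BE08,Ste26b,Ste26c}, and the superlinearity of the steering word
\cite{St26}, rest on the Subspace Theorem. Bugeaud \cite{Bug08} gave an explicit bound valid for
all $n$, which is linear in $n$. We know of no published bound for all large $n$ that gains a
power of $\log n$.

Several of our tools have older sources. The graph of factors is Rauzy's \cite{Rau83}.
Differentiating an approximation is the method of Kolchin \cite{Kol59} and Osgood \cite{Osg73}
in function fields. Pasten \cite{Pas21} builds derivations on the integers that respect a
prescribed additive relation, in connection with the $abc$ conjecture.
Proposition~\ref{prop:cut} is a Pad\'e construction by the box principle, in the spirit of the
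methods of Runge and Mahler. Lemma~\ref{lem:crit} is a crude form of effective elimination
through Perron's theorem; sharp forms are in \cite{Jel05,DKS13}.

\section{The theorem for a rational base}\label{sec:main}

Fix $x\in\Q\setminus\{0,1,-1\}$, and let $S$ be the set of places $v$ of $\Q$ with $|x|_v<1$.
Let $(a_k)_{k\ge1}$ be a bounded sequence of integers, and $p(n)$ the number of its factors of
length $n$. For $v\in S$ put $\xi_v=\sum_{k\ge1}a_kx^k\in\Q_v$, and write
$\xi=(\xi_v)_{v\in S}$.

\begin{theorem}\label{thm:main}
Suppose that every $\xi_v$ is a root of a squarefree polynomial $F\in\Z[X]$, and that no
rational number equals $\xi_v$ for all $v\in S$. Let $\eta<1/19$. Then there are $n_0$ and
$c_0>0$, effectively computable from $x$, $F$, $\max|a_k|$ and $\eta$, such that for every
$n\ge n_0$:
\begin{enumerate}
\item[(i)] $p(n)>n(\log n)^\eta$;
\item[(ii)] $p(m)>c_0\,m\log m/(\log\log m)^2$ for some $m$ with $n\le m\le n(\log n)^{10}$.
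\end{enumerate}
\end{theorem}

We keep these hypotheses until the end of Section~\ref{sec:window} and put $d=\deg F$. Implied
constants are effective and depend only on $x$, $F$ and $\max|a_k|$. The letter $c$ denotes a
sufficiently large constant of this kind, not always the same. The logarithmic height is $h$.

Embed $\Q$ diagonally in $\prod_{v\in S}\Q_v$, and let $\cO=\Z[x,x^{-1}]$. For $\alpha$ in this
product, respectively in $\cO$, put
\[
  \ord\alpha=\min_{|x|_v<1}\frac{\log|\alpha|_v}{\log|x|_v},\qquad
  \tp\alpha=\max_{|x|_v>1}\frac{\log|\alpha|_v}{\log|x|_v}.
\]
They play the roles of the lowest and highest exponent of a Laurent polynomial in $x$. An
element $\alpha\in\cO$ \emph{lives in} $[N,N']$ if $\ord\alpha\ge N$ and $\tp\alpha\le N'$. It has
\emph{radius} $D$ if it lives in $[-D,D]$.

\begin{lemma}\label{lem:ord}
\begin{enumerate}
\item[(a)] We have $\ord\alpha\beta\ge\ord\alpha+\ord\beta$ and
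  $\tp\alpha\beta\le\tp\alpha+\tp\beta$. Forming an integer combination whose coefficients have
  total absolute value $B\ge1$ lowers the least order, and raises the greatest top, by
  $O(\log2B)$ at most.
\item[(b)] If $\tp\alpha<\ord\alpha$, then $\alpha=0$. More generally, let
  $\alpha_1,\dots,\alpha_t$ live in intervals $I_1<\dots<I_t$ more than $c\log2t$ apart, and let
  $\ord\sum\alpha_j\ge N$. Then $\alpha_j=0$ whenever $\max I_j<N-c\log2t$.
\item[(c)] If $\alpha\ne0$ has radius $D$, then $h(\alpha)=O(D)$ and $\ord(1/\alpha)\ge-O(D)$.
\item[(d)] Every $z\in\Q$ satisfies $\ord(\xi-z)\le c(1+h(z))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the triangle inequality. Part (c) and the first claim of (b) follow from the product
formula. For the second claim of (b), apply the first to $\alpha_1,\alpha_2,\dots$ in turn. Part
(d) is Liouville's inequality. Indeed, if $F(z)\ne0$ and $|z-\xi_v|_v\le1$, then
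$|z-\xi_v|_v\gg|F(z)|_v\gg e^{-dh(z)}$. If $F(z)=0$, then $z$ and some $\xi_v$ are distinct roots
of $F$, so $|z-\xi_v|_v\gg1$.
\end{proof}

We use (a) and (c) without further mention.

\section{Sparse representations}\label{sec:sparse}

\begin{lemma}\label{lem:sparse}
Let $C\ge2$, $n\ge6$ and $p(n)\le Cn$. Put $\nu=cCn$. There are $1\le s\le4C$, elements
$w_0\ne0,w_1,\dots,w_s$ of $\cO$ of radius $\nu$, a set $\cK\subseteq\Z_{\ge0}$ of
\emph{positions}, and a \emph{type} $i(k)\in\{1,\dots,s\}$ for each $k\in\cK$, such that
\begin{equation}\label{eq:sparse}
  w_0\xi=\sum_{k\in\cK}w_{i(k)}x^k,
\end{equation}
and distinct positions of the same type are more than $n/4$ apart.
\end{lemma}

\begin{proof}
Choose $m$ with $n/2\le m<n$ and $p(m+1)-p(m)\le3C$. The Rauzy graph has the factors of length
$m$ as vertices. Each factor of length $m+1$ is an edge from its prefix to its suffix.

At most one edge leaving a given vertex has a period $\le m/2$. For if two such edges have periods
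$\pi$ and $\pi'$, then the last letter of each equals the letter $\pi+\pi'$ places earlier.
Declare one edge leaving each vertex to be \emph{regular}, taking the edge with a period
$\le m/2$ if there is one. There are at most $3C$ irregular edges. Two occurrences of the same
irregular edge are more than $m/2$ apart, since it has no period $\le m/2$.

From a vertex $u$ follow the regular edges, and let $b_0,b_1,\dots$ be the first letters of the
vertices visited. This sequence is eventually periodic, so $\Psi(u)=\sum_jb_jx^j$ is a rational
number, the same for every $v\in S$. Let $w_0=\prod(1-x^\pi)$, with one factor for each regular
cycle, $\pi$ being its length. These cycles are disjoint and there are at most $Cn$ vertices.
Hence $w_0$ and all $w_0\Psi(u)$ lie in $\cO$ and have radius $O(Cn)$.

With $u_k=a_k\cdots a_{k+m-1}$, telescoping gives
\[
  \xi=x\Psi(u_1)+\sum_{k\ge1}\bigl(a_k+x\Psi(u_{k+1})-\Psi(u_k)\bigr)x^k.
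\]
The bracket depends only on the edge $a_k\cdots a_{k+m}$, and it vanishes if that edge is
regular. Let $\cK$ consist of $0$ and the $k$ at which an irregular edge occurs. Use one type for
$0$ and one for each irregular edge, and multiply by $w_0$.
\end{proof}

Thus an interval of length $Xn$, $X\ge1$, contains $O(CX)$ positions. The next lemma is needed
only for part (ii) of the theorem.

\begin{lemma}\label{lem:gaps}
In the construction above, let $N\ge2n$ and suppose $p(n')\le Cn'$ for $n\le n'\le6N$. Then there
are $O(C\log(N/n))$ integers such that every difference of consecutive elements of
$\cK\cap[0,N)$ is a combination of them with integer coefficients $O(1)$.
\end{lemma}

\begin{proof}
Take the first difference as one of the integers. Fix a base vertex on each regular cycle, and
let $\rho(u)$ be the number of regular steps from $u$ to a base vertex. For consecutive positions
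$1\le k<k'$ the path from $u_{k+1}$ to $u_{k'}$ is regular. So
\[
  k'-k=1+\rho(u_{k+1})-\rho(u_{k'})+t\pi,
\]
where $\pi$ is the length of the cycle reached from $u_{k+1}$, and $t$ counts the steps of the
path that leave the base vertex. The numbers $\rho(u_{k+1})$, $\rho(u_{k'})$ and $\pi$ take $O(C)$
values. This deals with all pairs having $t<10$.

Call a position $k'\ge1$ an \emph{exit} if $u_{k'}$ has a period $\le m/4$. If $t\ge10$, then
$u_{k'}$ is on the cycle and $k'-k>9\pi$. So $k'-k>n$ or $k'$ is an exit. Exits are more than
$m/2$ apart. Indeed, suppose $k'<k''\le k'+m/2$ are exits with periods $\pi,\pi'$, and let
$j=k'+m$. Then $a_j=a_{j-\pi'}=a_{j-\pi-\pi'}=a_{j-\pi}$, so the edge at $k'$ has period $\pi$ and
is regular, a contradiction.

Give a consecutive pair the class $M=n$ if $k'-k\le n$ and $k'$ is an exit. Give it the class
$M=2^jn$, $j\ge1$, if $M/2<k'-k\le M$. It remains to show that each class $M<2N$ has $O(C)$
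distinct differences. Within a class the $k'$ are more than $M/4$ apart, so we may ignore the
$O(1)$ pairs with $k\le M$. The factor $a_k\cdots a_{k'+m}$ shows that $(k,k')$ is a pair of
class $M$. For each difference and each $0\le o<M$, some factor of length $3M$ contains such a
pair, with this difference, at offset $o$. One factor of length $3M$ contains $O(1)$ pairs of
class $M$. So there are $O(p(3M)/M)=O(C)$ differences.
\end{proof}

\section{Derivations}\label{sec:der}

\subsection{Cutting a relation}
Let $w=(w_0,\dots,w_s)$, $s\ge1$, be any tuple in $\cO$ of radius $\nu$. A \emph{frame} is a tuple
$\ell\in\Z^r$, $r\ge1$. A \emph{form} is an element of
$\Z[Y_1^{\pm1},\dots,Y_r^{\pm1}][W_0,\dots,W_s]$ that is homogeneous in $W$. Its degree is its
degree in $W$. We use the following terms.
\begin{itemize}
\item The \emph{value} of $P$ is $P^*=P(x^{\ell_1},\dots,x^{\ell_r},w)$.
\item The \emph{weight} of a term with $Y$-part $Y^{\mathbf v}$ is $\langle\mathbf v,\ell\rangle$.
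  We write $P_{<N}$ and $P_{\ge N}$ for the sums of the terms of weight $<N$ and $\ge N$.
\item $P$ has \emph{size} $\Lambda$ if its $Y$-exponents are at most $\Lambda$ in absolute value
  and its coefficients have total absolute value at most $e^\Lambda$.
\end{itemize}
Fix $\Lambda\ge1$, put $\Lambda'=c(rs\Lambda)^2$, and assume $\Lambda'\le\nu$.

\begin{proposition}\label{prop:cut}
Let $G$ be a form of degree between $1$ and $d$ and of size $\Lambda$, with $\ord G^*\ge N$. Then
\begin{equation}\label{eq:cut}
  G=G_{\ge N}+\frac{P_0}{Q_0}+\sum_{j\ge0}\frac{R_j}{Q_jQ_{j+1}},\qquad Q_j^*\ne0,\quad R_j^*=0,
\end{equation}
where the sum is finite and $P_0,Q_j,R_j$ are forms of degree at most $2ds$ and size $\Lambda'$.
The weights of $Q_j$ are $O(s\nu)$, those of $P_0$ are $N+O(s\nu)$, and those of $R_j$ are
$N-j\nu+O(s\nu)$.

If $G$ is linear, the $Q_j$ can be taken of degree $0$, and $P_0,R_j$ linear. Suppose moreover
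that the terms of $G$ with weights in any one interval of length $s\nu$ involve $O(r')$ of the
variables $Y$. Then so does each of $P_0,Q_j,R_j$, and $r$ may be replaced by $r'$ in $\Lambda'$.
\end{proposition}

The point is that the spread $O(s\nu)$ of the weights depends neither on $r$ nor on $\Lambda$.

\begin{proof}
Let $d'=\deg G$. Put $\Theta=cs\nu$, or $\Theta=c\nu$ for the linear version. A form of size
$\Lambda'$ and degree at most $ds$ (at most $1$ in the linear version) with weights in $[y,y']$ has
its value living in $[y-\Theta/4,y'+\Theta/4]$.

\emph{Step 1: counting values.} Let $\cA(i,t,y)$ be the set of values of the forms of degree
$td'$ with weights in $[y,y+\Theta)$, exponents at most $i\Lambda$, and each coefficient at most
$e^{i\Lambda}$ in absolute value. Put
\[
  \Phi(i,t)=\int_{-\infty}^{\infty}\log\#\cA(i,t,y)\,dy.
\]
Then $\Phi(i,0)$ is nondecreasing, $\Phi(0,0)=\Theta\log3$, and
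$\Phi(i,0)\le\Theta(2i\Lambda+2)^{r+1}$. Hence $\Phi(i_0+s,0)\le2\Phi(i_0,0)$ for some
$i_0=O(rs\log(2rs\Lambda))$. Also, $\Phi(i,t)$ is at most $\Phi(i,0)$ times the number of
monomials of degree $td'$ in $W$. So
\[
  \Phi(i_0+s,s)\le2^{(d+1)s}\Phi(i_0+s,0)\le2^{(d+2)s}\Phi(i_0,0).
\]
Take the least $t<s$ with $\Phi(i_0+t+1,t+1)\le2^{d+2}\Phi(i_0+t,t)$, and put $i=i_0+t$ and
$\mu=2^{d+2}+1$. Then $\Phi(i,t)>0$, so
\begin{equation}\label{eq:entropy}
  \Phi(i+1,t+1)<\mu\,\Phi(i,t).
\end{equation}
In the linear version \eqref{eq:entropy} holds with $i=i_0$, $t=0$ and $\mu=2s+3$. In both
versions $\mu\Theta=O(s\nu)$.

\emph{Step 2: one cut.} Fix $j\ge0$, and put $N_j=N-j\nu$ and $G_j=G_{<N_j}$. Then
$\ord G_j^*\ge N_j-O(\nu)$. By \eqref{eq:entropy} and the translation invariance of the
integral, there is $y$ with
\[
  \prod_{0\le l<\mu}\#\cA(i,t,y+2l\Theta)>\#\cA(i+1,t+1,y+N_j-\Theta).
\]
Choose a form for each value on the left, and consider all sums $Q$ of one chosen form for each
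$l$. By Lemma~\ref{lem:ord}(b) these sums have distinct values. The part of $QG_j$ with weights in
$[y+N_j-\Theta,y+N_j)$ has its value in the set on the right. Subtracting two of the sums, we get
$Q_j$ with $Q_j^*\ne0$ for which this part of $Q_jG_j$ has value $0$.

Put $P_j=(Q_jG_j)_{\ge y+N_j}$. The number
\[
  Q_j^*G_j^*-P_j^*=\bigl((Q_jG_j)_{<y+N_j-\Theta}\bigr)^*
\]
has order at least $y+N_j-\Theta/2$, by the left side. It has top at most $y+N_j-3\Theta/4$, by
the right side. So it is $0$. Divide $P_j$ and $Q_j$ by a $Y$-monomial of $Q_j$. They then have
weights $N_j+O(s\nu)$ and $O(s\nu)$, and size $O((rs\Lambda)^2)$. If $G_j=0$, as happens for all
large $j$, take $P_j=0$ and $Q_j=1$ instead.

\emph{Step 3: telescoping.} The forms
\[
  R_j=Q_jQ_{j+1}(G_j-G_{j+1})-Q_{j+1}P_j+Q_jP_{j+1}
\]
have value $0$ and satisfy \eqref{eq:cut}. Finally, only the terms of $G_j$ of weight at least
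$N_j-(2\mu+1)\Theta$ enter the construction of $Q_j$ and $P_j$. Carrying out the count with just
the variables in these terms gives the last assertion.
\end{proof}

\subsection{Admissible derivations}
Assume now $w_0\ne0$. A \emph{derivation} with coordinates
$(\lambda,w')\in\Q^r\times\Q^{s+1}$ is the map
\[
  \dd P=\sum_j\lambda_j\Bigl(Y_j\frac{\partial P}{\partial Y_j}\Bigr)^*
  +\sum_iw_i'\Bigl(\frac{\partial P}{\partial W_i}\Bigr)^*.
\]
It extends to quotients whose denominator has nonzero value. Let $\cR$ be the set of forms of value
$0$, degree at most $2ds$, size $2\Lambda'$ and weights in $[-cs\nu,cs\nu]$. Each $R_j$ in
\eqref{eq:cut} is a $Y$-monomial times an element of $\cR$.

Call $\dd$ \emph{admissible} if it kills $\cR$ and $w_0'=0$. These are linear equations for
$(\lambda,w')$ with coefficients of radius $O(s\nu)$. By Euler's identity the derivation $(0,w)$
kills $\cR$, and also every quotient of two forms of equal degree. So $w_0'=0$ can always be
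arranged by subtracting a multiple of it.

\begin{corollary}\label{cor:cont}
Let $\dd$ be admissible, with coordinates of order at least $-O(L)$, where $L\ge s\nu$.
\begin{enumerate}
\item[(a)] For $G$ as in Proposition~\ref{prop:cut}, $\ord\dd G\ge N-O(L)$. In particular
  $G^*=0$ implies $\dd G=0$.
\item[(b)] If $g$ is a linear form of size $\Lambda/c\ge1$ and $\ord(g^*-w_0\xi)\ge N\ge c\nu$,
  then $\ord\dd g\ge N-O(L)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply $\dd$ to \eqref{eq:cut}. The sum over $j$ contributes nothing, since
$R_j^*=\dd R_j=0$. For (b), put $z=g^*/w_0$ and $G=W_0^dF(g/W_0)$. Then $z-\xi$ and $G^*$ have
order at least $N-O(\nu)$. Moreover $\dd G=w_0^{d-1}F'(z)\,\dd g$, and $|F'(z)|_v\gg1$ for $v\in S$
because $\xi_v$ is a simple root. Now use (a).
\end{proof}

\subsection{Critical values}
The next lemma will supply nontrivial admissible derivations.

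\begin{lemma}\label{lem:crit}
Let $P_1,\dots,P_k\in\Z[Z,X_1,\dots,X_N]$ have degree at most $D$ in each $X_i$, degree at most
$D'$ in $Z$, and coefficients of total absolute value at most $e^H$, where $N,D,D',H\ge1$. Suppose
that they vanish at a rational point $(z,\theta)$, and that $dZ$ is a linear combination of their
differentials there. Then
\[
  h(z)\le(2ND)^{O(N)}(H+\log D').
\]
\end{lemma}

\begin{proof}
We may assume $k\le N+1$. Put $N'=N+k$, and consider in $\mathbb C^{N'+1}$ the equations
\[
  P_j=0,\qquad\sum_j\mu_j\frac{\partial P_j}{\partial X_i}=0,\qquad
  \sum_j\mu_j\frac{\partial P_j}{\partial Z}-1=0
\]
in $(Z,X,\mu)$. On the smooth locus of any irreducible component of the solution set,
$dZ=\sum\mu_j\,dP_j=0$. So there is a component $V$ on which $Z=z$. Let $\gamma$ be its
codimension. Let $f_1,\dots,f_\gamma$ be linear combinations of the left sides, and
$f_{\gamma+1},\dots,f_{N'+1}$ polynomials of degree one, all with indeterminate coefficients $U$.
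For a general complex value of $U$, the $f_i$ have an isolated common zero on $V$.

Let $t=O(N^2)$ be the number of variables $Z,U$. Put $\alpha=6((N'+1)D)^{N'}$ and
$\beta=t(N'+1)\alpha D'$. We seek $\Gamma\in\Z[Z,U,T_1,\dots,T_{N'+1}]$ with
$\Gamma(Z,U,f_1,\dots,f_{N'+1})=0$, of degree $<\alpha$ in each $T_i$ and $<\beta$ in each other
variable. There are $\beta^t\alpha^{N'+1}$ unknown coefficients. The number of equations is at most
$3\beta^t((N'+1)\alpha D)^{N'}$, which is half as many. Siegel's lemma gives $\Gamma\ne0$ whose
coefficients have logarithms bounded as in the statement.

Let $\Gamma_0$ be the lowest homogeneous part of $\Gamma$ in $T$. At an isolated zero the map
$f=(f_i)$ is open. So for general $U$ and any $\tau$, the equation $f=\varepsilon\tau$ has
solutions with $Z\to z$ as $\varepsilon\to0$. Hence $\Gamma_0(z,U,\tau)=0$ identically in $U$ and
$\tau$. Thus $z$ is a root of a nonzero polynomial whose coefficients are among those of $\Gamma$.
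\end{proof}

\section{Every length: proof of Theorem~\ref{thm:main}(i)}\label{sec:all}

We may assume $1/20\le\eta<1/19$. Let $n$ be large, put $C=\lceil(\log n)^\eta\rceil$, and
suppose $p(n)\le Cn$. Set
\[
  E=C^{12}(\log C)^2,\qquad N_*=\lceil e^E\rceil n,\qquad M=C^5n,\qquad\Lambda=e^{3E}.
\]
Then $\log n=C^{O(1)}$, and the condition $\eta<1/19$ gives
\begin{equation}\label{eq:budget}
  E\,C^7\log C=o(\log n).
\end{equation}

Apply Lemma~\ref{lem:sparse} and discard the positions $k\ge N_*$. As long as some nonempty subsum
of $\sum_{k\in\cK}w_{i(k)}x^k$ vanishes, discard its positions too. We keep the name $\cK$ for
what remains, and put $\cK_N=\cK\cap[0,N)$. Now $\#\cK=O(Ce^E)$, no nonempty subsum vanishes, and
\begin{equation}\label{eq:approx}
  \ord\Bigl(w_0\xi-\sum_{k\in\cK_N}w_{i(k)}x^k\Bigr)\ge N-O(\nu)\qquad(N\le N_*).
\end{equation}

Call an integer $N\in[M,N_*]$ \emph{good} if there is a frame with $r\le C^7\log C$ and
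$|\ell_j|\le N_*$ in which every $k\in\cK_N$ is the weight of a $Y$-monomial $y_k$ of size
$e^{2E}$. The integer $M$ is good, because $\#\cK_M=O(C^6)$. We shall show that $N+1$ is good if
$N<N_*$ is, and that $N_*$ is not good. Fix a good $N$ and its frame, and put
\[
  g=\sum_{k\in\cK_N}W_{i(k)}y_k.
\]
Section~\ref{sec:der} applies, since $\Lambda'=C^{O(1)}e^{6E}\le\nu$. No constant below depends on
$N$ or on the frame.

\subsection{The derivation}\label{ss:deriv}
By Dirichlet's theorem there are integers $\lambda_j$ and $1\le q'\le\lceil4e^{9E}\rceil^r$ with
$|q'\ell_j/n-\lambda_j|\le e^{-9E}/4$. By \eqref{eq:budget}, $q'$ and the $|\lambda_j|$ are at most
$n^{o(1)}$. So $q=\lfloor n/q'\rfloor=n^{1-o(1)}$ satisfies
\[
  |\ell_j-\lambda_jq|\le qe^{-9E}\qquad(1\le j\le r).
\]
Let $P\mapsto\overline P$ be the substitution $Y_j\mapsto x^{\ell_j-\lambda_jq}Z^{\lambda_j}$, and
put $z=x^q$. Then $\overline P(z,w)=P^*$. If $P$ has size $2\Lambda'$, then after clearing
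denominators $\overline P$ has degree $n^{o(1)}$ in $Z$, and its coefficients have total absolute
value at most $\exp(qe^{-2E})$.

Apply Lemma~\ref{lem:crit} to the $\overline P$, $P\in\cR$. The bound it gives is
$e^{O(C\log C)}(qe^{-2E}+\log n)$, which is less than $h(z)=qh(x)$. So $dZ$ is not a combination
of their differentials, and some rational tangent vector with $Z$-coordinate $z$ kills them all.
This gives an admissible derivation $\dd$ whose first coordinates are our integers $\lambda_j$.
By Cramer's rule we can choose $w'$ and $\Delta\ne0$ so that $\Delta$ and all $\Delta w_i'$ lie in
$\cO$ and have radius $L=cC^3n$.

The integer $\sigma_k=\dd y_k/y_k^*$ satisfies
\begin{equation}\label{eq:sigma}
  |\sigma_k-k/q|\le re^{-7E}<1/8.
\end{equation}
By \eqref{eq:approx} and Corollary~\ref{cor:cont}(b),
\begin{equation}\label{eq:dg}
  \dd g=\sum_{k\in\cK_N}(w'_{i(k)}+\sigma_kw_{i(k)})x^k\qquad\text{has order at least }N-O(L).
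\end{equation}

\begin{lemma}\label{lem:const}
Let $D$ be a form of degree $0$ with $D^*\ne0$, and let $\psi_0,\dots,\psi_s$ be linear forms in
$W_1,\dots,W_s$, all of size $C^{O(1)}e^{2E}$. Suppose that $\dd(\psi_j/D)=0$ for all $j$, and that
the $\psi_j^*$ live in intervals at least $\nu$ apart. Then some $\psi_j^*$ is $0$.
\end{lemma}

\begin{proof}
The $s+1$ forms $\overline{\psi_j}$ are linearly dependent over $\Q(Z)$. Taking minors, we find
forms $\pi_j$ of degree $0$ and size $C^{O(1)}e^{2E}$ such that
$\sum\overline{\pi_j}\,\overline{\psi_j}=0$ and not all $\overline{\pi_j}$ vanish. Let
$\partial=\sum\lambda_jY_j\,\partial/\partial Y_j$, which corresponds to $Z\,d/dZ$. For $t\le s$
the form $G_t=\sum_j(\partial^t\pi_j)\psi_j$ has size $\Lambda$. We have $G_0^*=0$. If $G_t^*=0$,
then Corollary~\ref{cor:cont}(a) gives
\[
  0=\dd G_t=G_{t+1}^*+(\dd D/D^*)G_t^*=G_{t+1}^*.
\]
So the Laurent polynomial $\Pi=\sum\psi_j^*\overline{\pi_j}$ vanishes at $z$ to order at least
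$s+1$.

Choose among the $\overline{\pi_j}$ a basis of their span over $\Q$. Its Wronskian is a nonzero
Laurent polynomial of logarithmic height at most $C^{O(1)}(qe^{-2E}+\log n)<h(z)$. So the
Wronskian does not vanish at $z$, and therefore $\Pi=0$. A suitable coefficient of $\Pi$ gives a
relation $\sum b_j\psi_j^*=0$ with integers $|b_j|\le e^n$, not all zero. Since $\nu\ge Cn$,
Lemma~\ref{lem:ord}(b) shows that each term of this relation vanishes.
\end{proof}

\subsection{Clusters}\label{ss:clusters}
We now replace the numbers $w_i,w_i'$ in \eqref{eq:dg} by sums of few powers of $x$. Use a second
frame, with one variable $T_k$ of weight $k$ for each $k\in\cK_N$. Take the tuple
$u=(\Delta w_i;\Delta w_i')_{1\le i\le s}$, of radius $O(L)$, and the linear form
\[
  G=\sum_{k\in\cK_N}(U'_{i(k)}+\sigma_kU_{i(k)})T_k.
\]
It has size $C^{O(1)}$ and value $\Delta\,\dd g$. An interval of length $O(sL)$ contains $O(C^5)$
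positions. So the linear version of Proposition~\ref{prop:cut} gives an identity \eqref{eq:cut}
in which each $R_j$ involves $O(C^5)$ of the $T_k$, has size $C^{O(1)}$, and has its weights in an
interval of length $O(C^4n)$.

At $T_k=x^k$ the equations $R_j=0$ define a subspace of $\Q^{2s}$ that contains $u$. At most $2s$
of the equations suffice. Divide each of these by one of its $T$-monomials and apply Cramer's rule.
We obtain at most $2s$ vectors $(A^t_1,\dots,A^t_s;B^t_1,\dots,B^t_s)$, indexed by $t$, whose
values span this subspace. Their entries are Laurent polynomials in a common set of $O(C^6)$ of the
$T_k$, of size $C^{O(1)}$ and with weights $O(M)$. Substituting these values for $(U;U')$ in
\eqref{eq:cut} gives, for every $t$,
\begin{equation}\label{eq:model}
  \ord\sum_{k\in\cK_N}\bigl((B^t_{i(k)}+\sigma_kA^t_{i(k)})T_k\bigr)^*\ge N-O(M).
\end{equation}

Let $\cU$ consist of $0$ and the weights occurring in the $A^t_i$ and $B^t_i$. Its elements are
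combinations of $O(C^6)$ fixed positions with integer coefficients $C^{O(1)}$. So
$\#\cU\le\exp(O(C^6\log C))$. Split the set $\cK_N+\cU$ into \emph{clusters} at all gaps longer than
$C^c$. Say that a position $k$ \emph{meets} a cluster if $k+\cU$ does.

An interval of length $M$ contains $O(C^6\#\cU)=n^{o(1)}$ points of $\cK_N+\cU$, so no cluster can
cross it. Hence each cluster is met by $O(C^6)$ positions and has diameter at most
\[
  \Omega=\exp(O(C^6\log C)).
\]
Call a cluster \emph{low} if it lies below $N-cM$. Let $A^t_{k,\cc}$ and $B^t_{k,\cc}$ be the parts
of $A^t_{i(k)}T_k$ and $B^t_{i(k)}T_k$ with weights in the cluster $\cc$. The coefficients in
\eqref{eq:model} have total absolute value $\exp(C^{O(1)})$. So Lemma~\ref{lem:ord}(b) gives
\begin{equation}\label{eq:cluster}
  \sum_k(B^t_{k,\cc}+\sigma_kA^t_{k,\cc})^*=0\qquad\text{for every low }\cc\text{ and every }t.
\end{equation}

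\subsection{The induction}

\begin{proposition}\label{prop:step}
If $N<N_*$ is good, then $N+1$ is good.
\end{proposition}

\begin{proof}
Join two elements of $\cK_N$ if they meet a common cluster. Their difference is then $O(M)$, and it
lies in $\cU-\cU+[-\Omega,\Omega]$. We claim that this graph has $O(C^7)$ components.

If the convex hull of a component meets a given interval of length $O(M)$, then the component has
an element within $O(M)$ of that interval. There are only $O(C^6)$ such components. In particular,
all but $O(C^6)$ components meet low clusters only. Let $\mathcal C$ be one of these, and put
$\psi=\sum_{k\in\mathcal C}W_{i(k)}y_k$. Summing \eqref{eq:cluster} over the clusters met by
$\mathcal C$ gives
\[
  \sum_{k\in\mathcal C}(B^t_{i(k)}+\sigma_kA^t_{i(k)})^*x^k=0\qquad\text{for every }t.
\]
Since $u$ is a combination of the vectors $(A^t;B^t)^*$, it follows that $\dd\psi=0$. Also
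$\psi^*\ne0$, because no subsum vanishes. By Lemma~\ref{lem:const} with $D=1$, there are no $s+1$
such components whose hulls are at least $M$ apart.

Among these components select the one that ends first, discard all that begin less than $M$ after
its end, and repeat. This stops after at most $s$ rounds, and each round removes $O(C^6)$
components. The claim follows.

Form a new frame from the integer $1$, the $O(C^6)$ positions that generate $\cU$, one position
from each component, and the integer $N$. It has $O(C^7)\le C^7\log C$ entries. Following a path
in the graph, we write each $k\in\cK_{N+1}$ as the weight of a monomial of size
$1+\#\cK\,(C^{O(1)}+\Omega)\le e^{2E}$.
\end{proof}

\subsection{The contradiction}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
By Proposition~\ref{prop:step}, $N_*$ is good. We use \S\S\ref{ss:deriv}--\ref{ss:clusters} with
$N=N_*$.

The \emph{pattern} of a cluster $\cc$ is the set of pairs $(\min\cc-k,\,i(k))$ for the $k$ that meet
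$\cc$. It has $O(C^6)$ elements, and $\min\cc-k\in\cU-[0,\Omega]$. So there are at most
$\exp(O(C^{12}\log C))=e^{o(E)}$ patterns. The pattern determines $\cc$ up to translation, because
$\cc$ is also a cluster of the union of the sets $k+\cU$ that meet it.

Suppose that two distinct low clusters $\cc$ and $\cc+\tau$ have the same pattern. If $k$ meets
$\cc$, then $k$ and $k+\tau$ have the same type, so $|\tau|>n/4\ge q/4$. By \eqref{eq:sigma}, the
integer $\sigma_{k+\tau}-\sigma_k$ differs from $\tau/q$ by less than $1/4$. It is therefore nonzero
and independent of $k$. Divide the equation \eqref{eq:cluster} for $\cc+\tau$ by $x^\tau$ and
subtract the one for $\cc$. This gives
\begin{equation}\label{eq:Azero}
  \sum_k(A^t_{k,\cc})^*=0\qquad\text{for every }t.
\end{equation}
So \eqref{eq:Azero} fails for at most $e^{o(E)}$ low clusters. Group these exceptional clusters
into \emph{blocks}, splitting at all gaps longer than $C^2M$. There is $N_1$ with
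$C^2M\le N_1\le e^{o(E)}n$ that bounds the diameter of every block.

The vector $(w_1,\dots,w_s)$ is in the span of the vectors $(A^t)^*$. By Cramer's rule there are a
Laurent polynomial $D$ with $D^*\ne0$, and linear forms $V_t$ in $W_1,\dots,W_s$, such that
$D^*w_i=\sum_t(V_tA^t_i)^*$ for $1\le i\le s$. They involve $O(C^6)$ of the $T_k$, and have size
$C^{O(1)}$ and weights $O(CM)$. For the $j$-th block put
\[
  \psi_j=\sum_tV_t\sum_{\cc\text{ in the block}}\ \sum_kA^t_{k,\cc}.
\]
Return to the first frame by $T_k\mapsto y_k$, which preserves weights and values. Then $D$ and the
$\psi_j$ have size $C^{O(1)}e^{2E}$, and the weights of $\psi_j$ are within $O(CM)$ of its block.
By \eqref{eq:Azero},
\begin{equation}\label{eq:blocks}
  \ord\Bigl(Dg-\sum_j\psi_j\Bigr)^*\ge N_*-O(CM).
\end{equation}
By Corollary~\ref{cor:cont}(a), the same bound holds for $\dd(Dg-\sum\psi_j)$. Combining the two
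bounds with \eqref{eq:dg}, we get
\[
  \ord\sum_j\Delta\,(D^*\dd\psi_j-\psi_j^*\dd D)\ge N_*-O(CM).
\]
The $j$-th term lies in $\cO$ and lives within $O(CM)$ of the $j$-th block. By
Lemma~\ref{lem:ord}(b), $\dd(\psi_j/D)=0$ for every block except perhaps the last. By
Lemma~\ref{lem:const}, at most $s+1$ blocks have $\psi_j^*\ne0$.

Let $\kappa\ge2$ be a constant. The intervals $[\kappa^lN_1,\kappa^{l+1}N_1)$, $0\le l\le2s+2$, lie
below $N_*$, and a block meets at most two of them. So one of them, say $[N_2,\kappa N_2)$, is
disjoint from the hull of every block with $\psi_j^*\ne0$. Let $\zeta$ be the sum of
$\psi_j^*/(D^*w_0)$ over the blocks below $N_2$. Then $h(\zeta)=O(N_2)$, with a constant independent
of $\kappa$. By \eqref{eq:approx} and \eqref{eq:blocks},
\[
  \ord(\xi-\zeta)\ge\kappa N_2-O(CM)\ge(\kappa-1)N_2.
\]
For $\kappa$ large this contradicts Lemma~\ref{lem:ord}(d).
\end{proof}

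\section{Short ranges: proof of Theorem~\ref{thm:main}(ii)}\label{sec:window}

Let $n$ be large and $C=\lfloor c_1\log n/(\log\log n)^2\rfloor$, with $c_1>0$ a small constant. It
suffices to refute the assumption that $p(m)\le Cm$ for all $n\le m\le C^{10}n$.

\subsection{The frame}
Put $J=C^8n$ and $N=3C^9n$. Since $p(J)\le CJ$, the same factor of length $J$ occurs at two indices
$1\le k_1<k_2\le CJ+1$. Take the representation \eqref{eq:sparse}, with no positions discarded. As
frame take $k_1$ and the integers of Lemma~\ref{lem:gaps}, so that $r=O(C\log C)$. For each value of
a difference of consecutive positions below $N$, fix a monomial of that weight and of size $O(1)$.
Let $y_k$ be the product of these monomials along the positions from $0$ to $k$, and put
\[
  g_t=\sum_{k\in\cK,\ k<t}W_{i(k)}y_k\qquad(t\le N).
\]
These forms have size $C^{O(1)}$. We take $\Lambda=C^c$ and use two facts.
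\begin{itemize}
\item By Cramer's rule, the admissible derivations have a basis with coordinates in $\cO$ of radius
  $O((r+s)s\nu)\le L:=C^3\nu$.
\item Let $\psi=\psi_1/\psi_2$ be a quotient of forms of equal degree $\le1$ and size $\Lambda$,
  with $\psi_2^*\ne0$. If all admissible derivations kill $\psi$, then $h(\psi^*)\le\sqrt n$.
\end{itemize}
For the second, note that $d\psi$ is then a combination of the differentials of $\cR$. Apply
Lemma~\ref{lem:crit} to $\cR$ and $Z\psi_2-\psi_1$, multiplied by monomials to make them
polynomials. There are $O(C\log C)$ variables, and degrees and logarithmic heights are $C^{O(1)}$.
So $h(\psi^*)\le\exp(O(C\log^2C))$, which is at most $\sqrt n$ if $c_1$ is small.

\subsection{The first derivative}
Put $J'=J-n$ and $f=g_{k_1+J'}-g_{k_1}$. We claim that there are $\beta\ne0$ and $\gamma$ in $\cO$,
with $\beta$ and $x^{-k_1}\gamma$ of radius $O(L)$, such that
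\begin{equation}\label{eq:first}
  \ord(\beta f^*-\gamma)\ge k_1+J-O(L).
\end{equation}
If $[k_1,k_1+J')$ contains no position, take $\beta=1$ and $\gamma=0$. Otherwise put
$\tau=k_2-k_1$. The positions and types in $[k_2,k_2+J')$ are those in $[k_1,k_1+J')$, shifted by
$\tau$. Hence $\tau>n/4$, and $g_{k_2+J'}=g_{k_2}+yf$ for a monomial $y$ of weight $\tau$. Since
$h(y^*)>\sqrt n$, some derivation of our basis has $\beta=\dd y/y^*\ne0$. Put
$\gamma=\dd g_{k_1}-x^{-\tau}\dd g_{k_2}$. Then
\[
  \beta f^*-\gamma=x^{-\tau}\dd g_{k_2+J'}-\dd g_{k_1+J'},
\]
and \eqref{eq:first} follows from Corollary~\ref{cor:cont}(b). The definition of $\gamma$ gives
$\tp\gamma\le k_1+O(L)$, and \eqref{eq:first} gives $\ord\gamma\ge k_1-O(L)$. This proves the claim.

\subsection{The second derivative}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Replace $w$ by $\tilde w=(\beta w_0,\dots,\beta w_s,x^{-k_1}\gamma)$, which has radius $O(L)$. The
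two facts above hold for $\tilde w$, with $\tilde L=O(C^3L)=O(C^7n)$ in place of $L$. Let
$\tilde g=g_{k_1}+W_{s+1}Y$, where $Y$ is the variable of weight $k_1$. By \eqref{eq:sparse} and
\eqref{eq:first}, its value at $\tilde w$ satisfies
\[
  \ord(\tilde g^*-\tilde w_0\xi)\ge k_1+J-O(L).
\]
Let $\dd$ belong to the new basis. Corollary~\ref{cor:cont}(b) gives
$\ord\dd\tilde g\ge k_1+J-O(\tilde L)$, while $\tp\dd\tilde g\le k_1+O(\tilde L)$. Since $J=C^8n$,
we get $\dd\tilde g=0$. So all admissible derivations kill $\tilde g/W_0$, and
$\zeta=\tilde g^*/\tilde w_0$ has height at most $\sqrt n$. But $\ord(\xi-\zeta)\ge J/2$, contrary
to Lemma~\ref{lem:ord}(d).
\end{proof}

\section{Integer bases and the steering word: proof of Theorems A and B}

\begin{proof}[Proof of Theorem~A]
Apply Theorem~\ref{thm:main} with $x=1/b$ to the digits of the fractional part of $\xi$. Here
$S=\{\infty\}$, and $\xi_\infty$ is algebraic and irrational.
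\end{proof}

\begin{proof}[Proof of Theorem~B]
Take $x=2/3$, so that $S=\{\infty,2\}$, and $a_k=2m_k-3m_{k-1}$. Then $|a_k|\le2$, and since
$m_0=1$,
\[
  \sum_{k=1}^Ka_kx^k=2m_Kx^K-2.
\]
The right side tends to $0$ in $\mathbb R$ and to $-2$ in $\Q_2$. These limits differ, so
Theorem~\ref{thm:main} applies with $F=X(X+2)$.
\end{proof}

\section{Remarks}

\begin{remark}
With $x$ a prime $l$, Theorem~\ref{thm:main} gives both bounds for the Hensel expansion of an
irrational algebraic element of $\Z_l$. With $x=v/u$, the proof of Theorem~B gives them for the
steering word of $(u/v)^k$, for all coprime $u>v\ge2$.
\end{remark}

\begin{remark}
The number $19$ is $6+6+7$. Up to logarithms, a cluster is met by $C^6$ positions, each can be
placed in $\exp(C^6)$ ways, and the frame has $C^7$ entries. We have not optimised these counts.
The main obstacle in part (i) is that $p(n)$ gives no control on the lengths of periodic stretches
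longer than $n$. Proposition~\ref{prop:step} recovers some control from the equation of $\xi$. In
part (ii) it comes from Lemma~\ref{lem:gaps} instead.
\end{remark}

\begin{remark}
The bound in Lemma~\ref{lem:crit} must be exponential in the number of variables, as repeated
squaring shows. We use it with about $C$ variables or more, and compare the result with $n$. So the
present argument stops near $C=\log n$.
\end{remark}

\begin{thebibliography}{DKS13}

\bibitem[AB07]{AB07} B.~Adamczewski and Y.~Bugeaud, \emph{On the complexity of algebraic
numbers I. Expansions in integer bases}, Ann. of Math. \textbf{165} (2007), 547--565.

\bibitem[Bug08]{Bug08} Y.~Bugeaud, \emph{An explicit lower bound for the block complexity of an
algebraic number}, Rend. Lincei Mat. Appl. \textbf{19} (2008), 229--235.

\bibitem[BE08]{BE08} Y.~Bugeaud and J.-H.~Evertse, \emph{On two notions of complexity of
algebraic numbers}, Acta Arith. \textbf{133} (2008), 221--250.

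\bibitem[DKS13]{DKS13} C.~D'Andrea, T.~Krick and M.~Sombra, \emph{Heights of varieties in
multiprojective spaces and arithmetic Nullstellens\"atze}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{46} (2013), 549--627.

\bibitem[Jel05]{Jel05} Z.~Jelonek, \emph{On the effective Nullstellensatz}, Invent. Math.
\textbf{162} (2005), 1--17.

\bibitem[Kol59]{Kol59} E.~R.~Kolchin, \emph{Rational approximation to solutions of algebraic
differential equations}, Proc. Amer. Math. Soc. \textbf{10} (1959), 238--244.

\bibitem[Osg73]{Osg73} C.~F.~Osgood, \emph{An effective lower bound on the ``Diophantine''
approximation of algebraic functions by rational functions}, Mathematika \textbf{20} (1973),
4--15.

\bibitem[Pas21]{Pas21} H.~Pasten, \emph{Arithmetic derivatives through geometry of numbers},
arXiv:2106.16165.

\bibitem[Rau83]{Rau83} G.~Rauzy, \emph{Suites \`a termes dans un alphabet fini}, S\'eminaire de
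Th\'eorie des Nombres de Bordeaux (1982--83), expos\'e 25.

\bibitem[St26]{St26} R.~Stephan, \emph{Superlinear complexity of the $(3/2)^n$ steering word},
arXiv:2607.11648.

\bibitem[Ste26b]{Ste26b} R.~Stephan, \emph{The exponent $1/4$ in three complexity bounds: integer
bases, continued fractions, and the $(3/2)^n$ steering word}, arXiv:2610.30937.

\bibitem[Ste26c]{Ste26c} R.~Stephan, \emph{The Evertse--Ferretti interval result for a set of
weights, and the exponent $1/2$ in three complexity bounds}, arXiv:2611.16536.

\end{thebibliography}

\end{document}
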